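\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\om}{\Omega}
\newcommand{\eps}{\epsilon}
\newcommand{\Div}{{\rm div}\,}
\newcommand{\cof}{{\rm cof}\,}
\newcommand{\tr}{{\rm tr}\,}
\newcommand{\loc}{{\rm loc}}
\newcommand{\reg}{\om_{\rm reg}}
\newcommand{\GL}{\R^{2\times 2}_{+}}
\newcommand{\sck}{\mathcal{K}}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}

\title{Interior regularity of local minimizers of a nonlinear elastic energy in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every strong local minimizer of the planar energy
\[E(u)=\int_\om \lambda|\nabla u|^2+h(\det\nabla u)\,dx\]
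is locally H\"older continuous with exponent $1/2$. Here $h$ is convex, blows up at zero and obeys a standard growth condition. No twist condition is imposed, and the exponent is optimal. Suppose in addition that $h'$ is locally Lipschitz and that $u$ has the boundary values of a homeomorphism $u_0$. Then $u$ restricts to a diffeomorphism of the open set $u^{-1}(u_0(\om))$, which has full measure, onto $u_0(\om)$. On that set it solves the Euler--Lagrange equations, and it is smooth if $h$ is. The proofs rest on two new differential inequalities and on a continuity method for minimizers.\\[1mm]
Keywords: Nonlinear elasticity, H\"older regularity, polyconvexity
\end{abstract}

\section{Introduction}

Minimizers of polyconvex stored energies have been known to exist since the work of Ball \cite{Ba77,BM84}. Whether they are smooth, whether they satisfy the Euler--Lagrange equations and whether their Jacobian stays away from zero all appear on his list of open problems \cite{Ba02}. We take up these questions for the compressible neo-Hookean energy
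\[E(u)=\int_\om\lambda|\nabla u|^2+h(\det\nabla u)\,dx,\]
where $\om\subset\R^2$ is a bounded Lipschitz domain, $\lambda>0$, and
\begin{itemize}
\item[(H1)] $h$ is convex and $C^1$ on $(0,\infty)$, $h(s)\to+\infty$ as $s\to0+$, and $h(s)=+\infty$ for $s\le0$;
\item[(H2)] $|sh'(s)|\le C(1+s+|h(s)|)$ for $s>0$.
\end{itemize}
For the results on differentiability we also require that
\begin{itemize}
\item[(H3)] $h'$ is locally Lipschitz on $(0,\infty)$.
\end{itemize}
Examples are $s^{-q}$ with $q>0$, $-\ln s$ and $(s-1)^2-\ln s$. A map $u\in W^{1,2}(\om,\R^2)$ of finite energy is a \emph{strong local minimizer} if there is $\gamma>0$ such that $E(v)\ge E(u)$ whenever $v-u\in W^{1,2}_0$ and $\|v-u\|_{\infty;\om}<\gamma$. Maps of finite energy have positive Jacobian a.e.\ and are therefore continuous \cite{Sv88}.

The regularity results known to us for minimizers of $E$ are conditional. Bauman, Owen and Phillips \cite{BOP1} found two maximum principles and a priori estimates for smooth equilibria. For power-type $h$ they showed that $C^{1,\beta}$ weak equilibria are smooth \cite{BOP2}, and Yan \cite{Ya} treated the class $C^1\cap W^{2,2}$. For related energies, Fuchs and Seregin \cite{FS} obtained H\"older continuity when $h(0)$ is finite or $(\det\nabla u)^{-1}\in L^{1+\eps}$, and Foss \cite{Fo} proved partial regularity under an equiintegrability hypothesis.

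The closest result is that of Bevan \cite{Be}. His $h$ is logarithmic near zero and affine near infinity, so it satisfies (H1) and (H2); it satisfies (H3) when its second derivative is bounded on the connecting interval, as in his examples. He proved that a strong local minimizer is H\"older continuous, with an unspecified exponent, wherever it has `positive twist', that is, wherever it maps small circles to star-shaped curves.

Even without blow-up, everywhere regularity cannot be expected from polyconvexity alone. Guerra and Tione \cite{GT2} have constructed a singular minimizer $\R^2\to\R^6$ of a smooth strongly polyconvex functional. In the positive direction they prove $C^1$ regularity for orientation-preserving stationary points of conformally invariant energies \cite{GT1}. There, as for the Lipschitz estimate for the Dirichlet energy in \cite{IKO}, the Hopf differential is holomorphic. For $E$ it is not.

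We remove the twist condition. Under (H1) and (H2), every strong local minimizer belongs to $C^{0,1/2}_\loc(\om)$, with an estimate that depends only on the energy (Theorem \ref{t:holder}). No larger exponent is possible (Proposition \ref{p:sharp}). Under (H3) much more is true (Theorem \ref{t:main}). A strong local minimizer is a local diffeomorphism, as smooth as $h$ allows, near every point at which it is locally one-to-one, and such points have full measure. If, as in \cite{Be}, its boundary values are those of a homeomorphism $u_0$, then it is regular at every point that it maps into the open set $u_0(\om)$.

One question is left open. We do not prove that an interior point cannot be mapped to $\partial u_0(\om)$; at such a point we obtain only the $C^{0,1/2}$ estimate. For the Dirichlet energy among monotone maps this kind of contact does occur, and minimizers are diffeomorphisms away from it \cite{CIKO}. For frictionless neo-Hookean problems it is conjectured in \cite{IOPR} that minimizers are homeomorphisms.

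The argument has three parts:
\begin{itemize}
\item[(i)] the maximum principles of \cite{BOP1} are supplemented by two inequalities in divergence form whose constants do not depend on $h$;
\item[(ii)] these are combined with a continuity method to show that minimizers are everywhere $C^1$ when $h$ is replaced by a function with bounded slope;
\item[(iii)] a given minimizer is approximated by such maps, and the estimates are passed to the limit.
\end{itemize}
Using null Lagrangians to compensate for a lack of convexity, as we do in (ii), is an idea of \v{S}ver\'ak; see \cite{GT1} for its history. In (iii) we borrow the comparison with a convex problem from the circle of ideas in \cite{Zh}, and Kneser's proof of the Rad\'o--Kneser--Choquet theorem \cite{Du}.

Sections \ref{s:ineq} and \ref{s:mild} carry out (i) and (ii). H\"older regularity is proved in Section \ref{s:holder} and differentiability in Section \ref{s:diff}. Two standard facts are recorded in the appendix.

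\subsection{Notation}
Discs and circles are written $B(x,r)$ and $S(x,r)$, with $B_r=B(0,r)$. The set of $2\times2$ matrices with positive determinant is $\GL$, and $\sck$ always denotes a compact subset of it. We write $\{\alpha,\beta\}=\alpha_{,1}\beta_{,2}-\alpha_{,2}\beta_{,1}$ and $s_\pm=\max\{\pm s,0\}$. The energy on a subset $D$ is $E(u;D)$. Dividing by $2\lambda$, we take $\lambda=1/2$. Adding an affine function to $h$ changes the energy by a null Lagrangian, so we assume $h(1)=h'(1)=0$.

For a map $w$ we put
\[F=\nabla w,\quad d=\det F,\quad n=|F|^2,\quad g=g(d):=h(d)-dh'(d),\quad z=\tfrac12n-g.\]
The function $z$ is the one studied in \cite{BOP1}. Note that $g$ is nonincreasing, $g(1)=0$ and $g\ge h$ on $(0,1]$.

We use several times the following iteration lemma \cite[Chapter V, Lemma 3.1]{Gi}. If $\phi\ge0$ is bounded and $\phi(r)\le\theta\phi(R)+C(R-r)^{-k}$ for $r_0\le r<R\le r_1$, with $\theta<1$, then $\phi(r_0)\le C'(r_1-r_0)^{-k}$.

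\section{Two differential inequalities}\label{s:ineq}

In this section $w\in W^{2,2}_\loc$. Either $h$ is smooth and convex on $\R$ with $h''\in C_c^\infty(0,\infty)$, or (H3) holds and $F$ stays locally in a compact subset of $\GL$. Let $\mu=h''(d)\ge0$, with $\mu=0$ where $h''$ does not exist. We \emph{define} $f$ by
\begin{equation}\label{EL}
\Delta w+\cof F\,\nabla h'(d)=f,
\end{equation}
and introduce the vector fields
\[\omega=\tfrac12\nabla n-F^T\Delta w,\qquad J=2(\vartheta_{,2},-\vartheta_{,1}),\qquad \vartheta=\arg\big(F_{11}+F_{22}+i(F_{21}-F_{12})\big).\]
The field $J$ is defined and divergence free where $d>0$. Since $\nabla g=-d\nabla h'(d)=F^T(\Delta w-f)$, we have
\begin{equation}\label{gradz}
\nabla z=\omega+F^Tf,\qquad \Div\omega=|D^2w|^2-|\Delta w|^2=-2\sum_i\{F_{i1},F_{i2}\}.
\end{equation}
Also, since $\vartheta$ is a function of $F$,
\begin{equation}\label{gJ}
\nabla g\cdot J=2\{g,\vartheta\}=2\sum_{i,k}\Big\{g\frac{\partial\vartheta}{\partial F_{ik}},F_{ik}\Big\}.
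\end{equation}

To compute at a point, rotate the domain and the target so that $F={\rm diag}(a,b)$, with $a,b>0$ if $d>0$. Set
\[X_1=w_{1,11},\quad Y_1=w_{1,22},\quad Z_1=w_{2,12},\quad P_1=aZ_1+bY_1,\quad t_1=\frac{\mu b^2}{1+\mu b^2}.\]
Quantities with index $2$ are obtained by exchanging $1\leftrightarrow2$ and $a\leftrightarrow b$. All expressions below split into a part with index $1$ and a symmetric part with index $2$. We compute the first, and drop the index on $X,Y,Z,P,t$. We have
\[\omega_1=bZ-aY,\quad J_1=\frac{2(Z-Y)}{a+b},\quad d_{,1}=bX+aZ,\quad n_{,1}=2(aX+bZ),\]
and $\Div\omega=2\sum_i(Z_i^2-X_iY_i)$. The first component of \eqref{EL} is $X+Y+b\mu d_{,1}=f_1$, which rearranges to
\begin{equation}\label{lap}
X+Y=L+(1-t)f_1,\qquad L:=-\frac{\mu b}{1+\mu b^2}(aZ-bY).
\end{equation}
In particular, if $F\in\sck$ then $|D^2w|^2\le C_\sck(\sum_i(Y_i^2+Z_i^2)+|f|^2)$, with $C_\sck$ independent of $\mu$.

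\begin{lemma}\label{l:q}
Where $d>0$, let $q=q_1+q_2$, with
\[q_1=\Big(1+\frac{ta^2}{b(a+b)}\Big)Z^2+\Big(1-\frac{tb}{a+b}\Big)Y^2.\]
Then
\begin{gather}
\Div\omega-\nabla g\cdot J\ge q-2|f|^2,\label{q1}\\
|\omega|^2\le2nq,\quad d|J|^2\le8q,\quad|FJ|^2\le8q,\quad d|\Delta w-f|^2\le4n(q+|f|^2).\label{q2}
\end{gather}
\end{lemma}
\begin{proof}
We have $g_{,1}=a(L-tf_1)$. By \eqref{lap}, half of the first part of the left-hand side of \eqref{q1} is
\[Z^2+Y^2-L\frac{aZ+bY}{a+b}+f_1\Big[\frac{ta}{a+b}Z-\Big(1-\frac{tb}{a+b}\Big)Y\Big].\]
The first three terms add up to $q_1$, and the square bracket is at most $\sqrt{2q_1}$ in absolute value. This gives \eqref{q1}.

The coefficient of $Y^2$ in $q_1$ is at least $a/(a+b)$. Hence the Cauchy--Schwarz inequality gives
\[\omega_1^2\le(a+b)^2q_1,\qquad J_1^2\le\frac{8q_1}{a(a+b)},\qquad dL^2\le(a+b)^2q_1,\]
and \eqref{q2} follows.
\end{proof}

The second inequality needs no assumption on the sign of $d$.

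\begin{lemma}\label{l:chi}
Let $\chi$ be locally Lipschitz. At almost every point where $n>0$ and $0\le2\chi(z)\le n\chi'(z)$,
\begin{equation}\label{chi}
\Div\Big(\frac{\chi(z)\,\omega}{n}\Big)\ge\frac{\chi'(z)}{4n}|\omega|^2+\frac{\chi(z)}{n^3}(a^2P_1^2+b^2P_2^2)-4\chi'(z)|f|^2.
\end{equation}
\end{lemma}
\begin{proof}
The first part of $n\,\Div\omega-\nabla n\cdot\omega$ factorizes as $2P(aZ-bX)$. By \eqref{lap}, $aZ-bX=(1-t)(P-bf_1)+2taZ$. Also $nZ=aP+b\omega_1$. Therefore
\[2P(aZ-bX)=2(1-t)P(P-bf_1)+\frac{4t}{n}(a^2P^2+abP\omega_1)\ge\frac{a^2}{n}P^2-\frac43\omega_1^2-b^2f_1^2.\]
Add the second part and multiply by $\chi/n^2$. The remaining term in \eqref{chi} is $\chi'\nabla z\cdot\omega/n$, which by \eqref{gradz} is at least $\chi'(\frac{11}{12}|\omega|^2/n-3|f|^2)$. Now use $\chi\le n\chi'/2$.
\end{proof}

Next is a weak form of the minimum principle for the Jacobian from \cite{BOP1}.

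\begin{lemma}\label{l:min}
Let $w$ be $C^1$, with $d>0$, near the closure of a bounded open set $O$. If $d\ge d_*$ on $\partial O$ and $f=0$ on $\{d<d_*\}$, then $d\ge d_*$ in $O$.
\end{lemma}
\begin{proof}
Let $\mathbf a=I+\mu\,\cof(F^TF)\ge I$. Where $f=0$ we have $\mathbf a\nabla d=\nabla d-(\cof F)^T\Delta w$. The divergence of the right-hand side is
\begin{equation}\label{detd}
2\sum_k\det F_{,k}=2\sum_i(X_i-Y_i)Z_i.
\end{equation}
Now $bX=d_{,1}-aZ$ and $bY=aZ-(1+\mu b^2)d_{,1}$, so
\[b(X-Y)Z=(2+\mu b^2)d_{,1}Z-2aZ^2\le Cd_{,1}^2.\]
Thus $\Div(\mathbf a\nabla d)\le C|\nabla d|^2$ on $O\cap\{d<d_*\}$. Testing with $(\exp(K(d_*-d))-1)_+$ for $K>C$ shows that $\nabla d=0$ on this set, which is therefore empty.
\end{proof}

Finally we record how inequalities such as \eqref{q1} produce regularity.

\begin{lemma}\label{l:hole}
Let $w\in W^{2,2}_\loc(B_1)$ and $\Theta(F)\in W^{1,2}_\loc$, and suppose that
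\[|D^2w|^2\le\sum_{i,k}\{\Theta_{ik}(F),F_{ik}\}+\Lambda^2.\]
Then for $\eta\in C^\infty_c(B_1)$ and any constant matrix $\Theta_0$,
\begin{equation}\label{cacc}
\int\eta^2|D^2w|^2\le C\int|\Theta(F)-\Theta_0|^2|\nabla\eta|^2+\Lambda^2\eta^2.
\end{equation}
If $\Theta$ is Lipschitz on the range of $F$, then $F$ is locally H\"older continuous. Moreover there are $C,\alpha>0$, depending only on the Lipschitz constant, such that for every matrix $A$ and $\rho\le1/2$,
\begin{equation}\label{decay}
\fint_{B_\rho}|F-(F)_{B_\rho}|^2\le C\rho^{2\alpha}\Big(\int_{B_1}|F-A|^2+\Lambda^2\Big).
\end{equation}
\end{lemma}
\begin{proof}
Multiply by $\eta^2$ and integrate the Jacobians by parts to get \eqref{cacc}. Choosing $\Theta_0$ to be a mean value over an annulus, Poincar\'e's inequality gives
\[\int_{B_r}|D^2w|^2\le C\int_{B_{2r}\setminus B_r}|D^2w|^2+C\Lambda^2r^2.\]
Widman's hole-filling, followed by \eqref{cacc} with $\Theta_0=\Theta(A)$, gives \eqref{decay}. The same holds about any centre.
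\end{proof}

\section{Regularity in the absence of blow-up}\label{s:mild}

\begin{definition}
A convex function $H\in C^\infty(\R)$ is \emph{mild} if $H''$ has compact support in $(0,\infty)$. Given $\Lambda\ge0$ and an integrand $W$, a map $v\in W^{1,2}(D,\R^2)$ is a \emph{$\Lambda$-minimizer} if
\[\int_DW(\nabla v)\le\int_DW(\nabla v+\nabla\varphi)+\Lambda|\varphi|\qquad\text{for all }\varphi\in W^{1,2}_0(D,\R^2).\]
\end{definition}

For the integrands of this section, a $\Lambda$-minimizer satisfies $\Div DW(\nabla v)=f$ with $|f|\le\Lambda$. Minimizers with prescribed boundary values exist, because nonnegative polyconvex integrands of quadratic growth are weakly lower semicontinuous in $W^{1,2}$ \cite{AF}.

Our aim is to show that $\Lambda$-minimizers of $\frac12|F|^2+H(\det F)$ are $C^1$. The Hessian of this integrand is unbounded, so we first modify it. Throughout the section we normalize $H=0$ on $(-\infty,0]$ and let $g(s)=H(s)-sH'(s)$, which is bounded. For small $\eps\ge0$ put
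\[W(F)=\tfrac12|F|^2+\varrho H(\tau),\qquad\varrho=1+\eps|F|^2,\qquad\tau=\det F/\varrho.\]
With $p=H'(\tau)$, $\theta=1+2\eps g(\tau)\ge\frac12$ and $N=\cof F-2\eps\tau F$, we find
\[S:=DW(F)=\theta F+p\,\cof F,\qquad DS(F)\xi=\theta\xi+p\,\cof\xi+\frac{H''(\tau)}{\varrho}(N\cdot\xi)N.\]
Since $|2\eps\tau|\le1$, we have $|DS|\le C(1+|F|^2/\varrho)$. This is bounded when $\eps>0$.

\begin{lemma}\label{l:theta}
There is $\eps_0>0$ such that for $0\le\eps\le\eps_0$ there is a smooth function $\Theta$, with
\[|\Theta(F)|\le C(1+|F|),\qquad|D\Theta(F)|\le C(1+|F|^2/\varrho),\]
for which every $W^{2,2}_\loc$ solution of $\Div S=f$ satisfies
\[|D^2w|^2\le\sum_{i,k}\{\Theta_{ik}(F),F_{ik}\}+C|f|^2.\]
The constants $\eps_0$ and $C$ depend only on $H$, and serve also for $sH$, $0\le s\le1$.
\end{lemma}
\begin{proof}
Let $\Pi=\varrho H''(\tau)|\nabla\tau|^2$ and $\mathcal Z=Z_1^2+Z_2^2$. By \eqref{detd} and Young's inequality, for some $K=K(H)$,
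\begin{equation}\label{dS}
\sum_kS_{,k}\cdot F_{,k}=\theta|D^2w|^2+2p\sum_k\det F_{,k}+\Pi\ge\tfrac14|D^2w|^2+\Pi-K\mathcal Z.
\end{equation}
We claim that, given $\kappa>0$, for all sufficiently small $\eps$,
\begin{equation}\label{claim}
\Div\omega-\nabla g(\tau)\cdot J\ge\mathcal Z-\kappa(|D^2w|^2+\Pi)-C_\kappa|f|^2.
\end{equation}
The equation reads $\theta\Delta w+N\nabla p=f$. Where $H''(\tau)=0$ the claim follows from \eqref{gradz}. Elsewhere $\tau$ lies in a fixed compact subset of $(0,\infty)$, and we may assume $a\ge b>0$. Let $\ell$ be a large constant.

Suppose $a\ge\ell$, and write $N={\rm diag}(N_1,N_2)$. As $b=\tau\varrho/a$, we have $|N_1|\le C\varrho/a$. Also $\varrho|\nabla p|^2\le C\Pi$. Hence
\[|N_1||\nabla p|\le C\varsigma\sqrt\Pi,\qquad|\nabla g(\tau)\cdot J|\le C\varsigma\sqrt\Pi\,|D^2w|,\qquad\varsigma:=\ell^{-1}+\sqrt\eps.\]
From the equation and $\varrho\tau_{,2}=N_2X_2+N_1Z_2$ we obtain
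\begin{align*}
-X_1Y_1&=Y_1^2-\theta^{-1}Y_1(f_1-N_1p_{,1}),\\
-X_2Y_2&=X_2^2-\theta^{-1}X_2f_2+\theta^{-1}p_{,2}(\varrho\tau_{,2}-N_1Z_2).
\end{align*}
Since $p_{,2}\tau_{,2}\ge0$, the left-hand side of \eqref{claim} is at least $2\mathcal Z-C|D^2w|(|f|+\varsigma\sqrt\Pi)$. This proves the claim if $\ell$ is large and $\eps$ small. Fix such an $\ell$.

If $a\le\ell$, then $F$ lies in a compact subset of $\GL$. So \eqref{EL} holds with $H$ in place of $h$ and with right-hand side $f+O(\eps)|D^2w|$. Moreover $\nabla g(\tau)\cdot J=\nabla g(d)\cdot J+O(\eps)|D^2w|^2$. For small $\eps$ the claim follows from \eqref{q1}, because $q\ge\mathcal Z$.

Now take $\kappa=1/(8K)$, with $K\ge1$, and add $K$ times \eqref{claim} to \eqref{dS}. The right-hand side of the sum is at least $\frac18|D^2w|^2-C|f|^2$. The left-hand side has the required form, up to a term $f\cdot\Delta w$ that can be absorbed, by \eqref{gradz}, \eqref{gJ} and the identity
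\[\sum_kS_{,k}\cdot F_{,k}=f\cdot\Delta w-\sum_i\big(\{S_{i1},F_{i2}\}-\{S_{i2},F_{i1}\}\big).\]
The functions $g(\tau)\,\partial\vartheta/\partial F_{ik}$ vanish unless $\det F\ge c>0$. They are therefore smooth, bounded and Lipschitz, uniformly in $\eps$.
\end{proof}

Lemma \ref{l:theta} is only an a priori estimate. Minimality allows us to convert it into a regularity theorem.

\begin{lemma}\label{l:cont}
If $0<\eps\le\eps_0$, every $\Lambda$-minimizer of $W$ belongs to $W^{2,2}_\loc$.
\end{lemma}
\begin{proof}
Let $W_s$ be the integrand built from $sH$. The assertion holds for $W_0$. We show that if it holds for $W_s$, for all $\Lambda$, then it holds for $W_{s'}$ when $|s-s'|$ is less than a constant independent of $s$. Constants here may depend on $\eps$.

For a matrix $A$ let
\[W^A_s(F)=W_s(F)-W_s(A)-S(A)\cdot(F-A)-p(A)\det(F-A),\]
which differs from $W_s$ by a null Lagrangian. Convexity gives $\varrho H(\tau)\ge g(\tau_0)\varrho+H'(\tau_0)\det F$ for every $\tau_0$. Taking $\tau_0=\tau(A)$ and using the bound on $DS$, we find
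\begin{equation}\label{WA}
\tfrac14|F-A|^2\le W_s^A(F)\le C|F-A|^2,\qquad|W_s^A-W_{s'}^A|\le C|s-s'||F-A|^2.
\end{equation}

Let $v$ be a $\Lambda$-minimizer of $W_{s'}$ on $B_1$, and set
\[\mathcal X(r)^2=\fint_{B_r}|\nabla v-(\nabla v)_{B_r}|^2+\Lambda^2r^2,\qquad\mathcal X=\mathcal X(1),\qquad A=(\nabla v)_{B_1}.\]
Let $w$ minimize $\int_{B_1}W_s^A(\nabla w)+(\Lambda+\mathcal X)|w-v|$ among maps with the boundary values of $v$. Then $w$ is a $(\Lambda+\mathcal X)$-minimizer of $W_s$, and $\|\nabla w-A\|_2\le C\mathcal X$. By hypothesis $w\in W^{2,2}_\loc$. Lemmas \ref{l:theta} and \ref{l:hole} then give, for each $\rho\le1/2$, an affine map $l$ with
\[\fint_{B_\rho}|w-l|^2\le C\rho^{2+2\alpha}\mathcal X^2.\]

Compare $w$ with $v$ and $v$ with $w$, and add the two inequalities. By \eqref{WA}, $\mathcal X\|w-v\|_1\le C|s-s'|\mathcal X^2$. Nash's inequality now yields
\[\|w-v\|_2^2\le C\|w-v\|_1\|\nabla(w-v)\|_2\le C|s-s'|\mathcal X^2.\]
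By \eqref{WA} with $A=\nabla l$, the usual cut-off argument (see \cite{Ev}) gives the Caccioppoli inequality
\[\fint_{B_{\rho/2}}|\nabla v-\nabla l|^2\le C\rho^{-2}\fint_{B_\rho}|v-l|^2+C\Lambda^2\rho^2.\]
Altogether,
\[\mathcal X(\rho/2)^2\le C(\rho^{2\alpha}+|s-s'|\rho^{-4})\mathcal X(1)^2.\]
Choose $\rho$, and then $|s-s'|$, so small that the factor is at most $1/4$. By scaling, the estimate holds on every disc. Campanato's criterion shows that $\nabla v$ is continuous. By \eqref{WA}, $W_{s'}^A$ is uniformly convex near $A$, so difference quotients on small discs give $v\in W^{2,2}_\loc$.
\end{proof}

\begin{theorem}\label{t:mild}
If $H$ is mild, every $\Lambda$-minimizer $v$ of $\frac12|F|^2+H(\det F)$ belongs to $C^1\cap W^{2,2}_\loc$.
\end{theorem}
\begin{proof}
We work on a disc. Let $w_\eps$ minimize $\int W(\nabla w)+(\Lambda+1)|w-v|$ with the boundary values of $v$. These maps are bounded in $W^{1,2}$. Since $|\varrho H(\tau)-H(\det F)|\le C\eps|F|^2$, comparison of $w_\eps$ with $v$ and of $v$ with $w_\eps$ gives $\|w_\eps-v\|_1\le C\eps$. By Lemmas \ref{l:cont} and \ref{l:theta}, and \eqref{cacc} with $\Theta_0=0$, the $w_\eps$ are bounded in $W^{2,2}_\loc$. Hence $v\in W^{2,2}_\loc$.

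By \eqref{gradz}, the function $z$ associated with $v$ satisfies
\[\Delta z=-2\sum_i\{F_{i1},F_{i2}\}+\Div(F^Tf),\qquad F^Tf\in L^4_\loc.\]
Wente's theorem \cite{We} says that the Dirichlet problem for $\Delta\varphi=\{\alpha,\beta\}$, with $\alpha,\beta\in W^{1,2}$ and zero boundary values, has a bounded solution. So $z$ is locally bounded. As $g$ is bounded, $v$ is locally Lipschitz. Lemma \ref{l:theta} with $\eps=0$ and Lemma \ref{l:hole} now show that $\nabla v$ is continuous.
\end{proof}

\section{Approximation and H\"older regularity}\label{s:holder}

From now on $h$ satisfies (H1) and (H2), and $u$ is a strong local minimizer.

\subsection{The approximating problems}

Let $\hat h_j$ equal $h$ on $[1/j,j]$ and be extended by its tangent lines. Then $0\le\hat h_j\uparrow h$ on $\R$. Mollify $\hat h_j$ on a sufficiently small scale and add a small constant, to obtain a mild function $h_j$. We can arrange that $g_j(s):=h_j(s)-sh_j'(s)$ vanishes at $s=1$, that $|h_j-\hat h_j|\le1/j$, and that $g_j\to g$ locally uniformly on $(0,\infty)$. By (H2) and Gronwall's inequality there are $C$ and $m\ge1$, independent of $j$, such that
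\begin{equation}\label{growth}
|g_j(s)|\le C(1+|s|+|h_j(s)|)\quad(s\in\R),\qquad|g_j(s)|\le Cs^m\quad(s\ge1).
\end{equation}
Note that $g_j\ge0$ on $(-\infty,1]$ and $g_j\le0$ on $[1,\infty)$. Under (H3), the $h_j''$ are locally uniformly bounded on $(0,\infty)$. Let $E_j$ be the energy built from $h_j$.

Call an open set $D\Subset\om$ \emph{small} if ${\rm diam}\,u(\overline D)<\gamma$. For a global minimizer, every $D\Subset\om$ may be regarded as small.

\begin{lemma}\label{l:approx}
Let $D$ be small, $U\subset D$ open and $0<\delta\le1$. Let $v_j$ minimize
\[E_j(v;D)+\delta\int_U|v-u|\]
over $u+W_0^{1,2}(D,\R^2)$. Then $v_j\in C^1\cap W^{2,2}_\loc(D)$, and $v_j$ solves \eqref{EL} for $h_j$, with $|f|\le\delta$ on $U$ and $f=0$ elsewhere. A subsequence converges strongly in $W^{1,2}$ to a minimizer $v$ of $E(\cdot\,;D)$ in the same class. Moreover $E(v;D)=E(u;D)$ and $v=u$ on $U$.
\end{lemma}
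\begin{proof}
The first assertion is Theorem \ref{t:mild}.

Next we check that $u$ minimizes $E(\cdot\,;D)$. Let $v\in u+W^{1,2}_0(D)$ have finite energy, let $e$ be a unit vector, and let $c>\max_{\overline D}e\cdot u$. Then $\psi=(e\cdot v-c)_+\in W^{1,2}_0(D)$, so
\[\int_{\{\psi>0\}}\det\nabla v=\int_D\{\psi,e^\perp\cdot v\}=0.\]
Hence $\psi=0$. Thus $v$ takes values in the convex hull of $u(\overline D)$, and $\|v-u\|_\infty<\gamma$.

We have $E_j(v_j;D)+\delta\int_U|v_j-u|\le E(u;D)+|D|/j$. Let $v$ be a weak limit of the $v_j$. Each functional $\int\hat h_k(\det\nabla v)$ is weakly lower semicontinuous, so by monotone convergence
\[\liminf_j\int_Dh_j(\det\nabla v_j)\ge\int_Dh(\det\nabla v).\]
It follows that $E(v;D)+\delta\int_U|v-u|\le E(u;D)$. So equality holds throughout, $v=u$ on $U$, and $\|\nabla v_j\|_2\to\|\nabla v\|_2$.
\end{proof}

\subsection{Estimates independent of $j$}

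\begin{proposition}\label{p:z}
Let $w\in C^1\cap W^{2,2}_\loc(B_3)$ solve \eqref{EL} for $h_j$, with $|f|\le\delta\le1$ and $\int_{B_3}(n+|g|)\le E_0$. There are constants $M\ge1$, $C$ and $\delta_0$, depending only on $h$ and $E_0$, such that the following hold for all large $j$.
\begin{itemize}
\item[(i)] $\int_{B_1\cap\{F\in\sck\}}|D^2w|^2\le C_\sck$. Here $C_\sck$, and how large $j$ must be, depend also on $\sck$.
\item[(ii)] If $\delta\le\delta_0$, then $\|(z-M)_+\|_{2;B_1}\le C\delta$.
\item[(iii)] If $M'\ge M$ and $f=0$ on $\{z>M'\}$, then $z\le M'$ in $B_1$.
\end{itemize}
\end{proposition}
\begin{proof}
\textbf{Step 1.} Fix $T\ge1$. On $\{z\ge-T\}$ we have $n\ge n_T>0$ for large $j$. Indeed, either $g\ge T+1$ and $n\ge2$, or $g<T+1$, in which case $d$ is bounded below and $n\ge2d$. Define
\[\chi(z)=z\quad(z\ge1),\qquad\chi(z)=\Big(\frac{(z+T)_+}{1+T}\Big)^k\quad(z\le1),\]
with $k\ge1+2(1+T)/n_T$. On $\{d\le1\}$ we have $n\ge2z$, so $2\chi\le n\chi'$ there. Let
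\[V=\frac{2\chi(z)}{n}\,\omega\quad\text{on }\{d\le1\},\qquad V=\omega-gJ\quad\text{on }\{d\ge1\}.\]
On $\{d=1\}$ we have $g=0$ and $z=n/2\ge1$. So $V=\sigma\omega+g_-J$, where $\sigma$ is a locally Lipschitz function of $F$, and $\Div V$ can be computed separately on the two sets.

By Lemmas \ref{l:q} and \ref{l:chi}, $\Div V\ge\mathcal G-C$, where
\[\mathcal G=\frac{\chi'}{2n}|\omega|^2+\frac{2\chi}{n^3}(a^2P_1^2+b^2P_2^2)\quad\text{on }\{d\le1\},\qquad\mathcal G=q\quad\text{on }\{d>1\}.\]
By \eqref{q2}, $|V|^2\le C(1+n+g_-^2/d)\,\mathcal G$, where $g_-^2/d$ means zero if $d\le1$. By \eqref{growth}, $g_-^2/d\le Cg_-^{2-1/m}$. Also $g_-\le1+\zeta$, where $\zeta=(z-1)_+$. Testing with the square of a cut-off function gives, for $1\le r<R\le5/2$,
\begin{equation}\label{G}
\int_{B_r}\mathcal G\le\frac{C}{(R-r)^2}\big(1+\|\zeta\|_{2;B_R}\big)^{2-1/m}.
\end{equation}
On $\{z>1\}$ we have $|\omega|^2\le2n\mathcal G$, so \eqref{gradz} gives $|\nabla\zeta|\le C\sqrt n\,(1+\sqrt{\mathcal G})$. By the Cauchy--Schwarz inequality and the embedding $W^{1,1}\subset L^2$,
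\[\|\zeta\|_{2;B_r}\le C\|\zeta\|_{1,1;B_r}\le\frac{C}{R-r}\big(1+\|\zeta\|_{2;B_R}\big)^{1-1/(2m)}.\]
Young's inequality and the iteration lemma bound $\|\zeta\|_{2;B_2}$. Hence
\begin{equation}\label{G2}
\int_{B_{3/2}}\mathcal G+\zeta+|\nabla\zeta|\le C(h,E_0,T).
\end{equation}
Given $\sck$, choose $T$ so that $z\ge1-T$ when $F\in\sck$. Since $\omega_i^2+P_i^2=n(Y_i^2+Z_i^2)$, the remark after \eqref{lap} shows that $|D^2w|^2\le C_\sck(\mathcal G+1)$ on $\{F\in\sck\}$. This proves (i).

\textbf{Step 2.} By \eqref{G2} with $T=1$, there is $r\in(1,3/2)$ such that $z\le M$ on $S(0,r)$, where $M=M(h,E_0)\ge1$. Let $M'\ge M$. On $\{z\ge1\}$ we have $n\ge2$, so Lemma \ref{l:chi} applies to $\chi(z)=(\exp(z-M')-1)_+$. Integrate \eqref{chi} over $B_r$ and use \eqref{gradz}. For $\psi=(\exp((z-M')/2)-1)_+\in W^{1,2}_0(B_r)$ this gives
\[\|\psi\|_2^2\le C\|\nabla\psi\|_1^2\le CE_0\int_{\{\psi>0\}}\frac{|\nabla\psi|^2}{n}\le C\int_{\{\psi>0\}}(1+\psi)^2|f|^2.\]
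In case (iii) the right-hand side vanishes. In case (ii) take $M'=M$; for small $\delta$ we can absorb $\psi^2$, and $(z-M)_+\le2\psi$.
\end{proof}

\subsection{H\"older regularity}

\begin{theorem}\label{t:holder}
Assume (H1) and (H2). Every strong local minimizer $u$ belongs to $C^{0,1/2}_\loc(\om,\R^2)$. More precisely, let $B(x_0,3r)$ be small, with $E(u;B(x_0,3r))\le E_0r^2$. Then there are $M$ and $C$, depending only on $h$ and $E_0$, such that
\begin{equation}\label{zM}
\tfrac12|\nabla u|^2\le g(\det\nabla u)+M\quad\text{a.e.\ in }B(x_0,r),
\end{equation}
and, for $x\in B(x_0,r/2)$ and $\rho\le r/2$,
\begin{equation}\label{morrey}
\int_{B(x,\rho)}|\nabla u|^2+g_+(\det\nabla u)\le Cr\rho.
\end{equation}
\end{theorem}
\begin{proof}
By scaling, take $x_0=0$ and $r=1$. Apply Lemma \ref{l:approx} with $U=D=B_3$, so that $v_j\to u$ strongly. By \eqref{growth}, Proposition \ref{p:z} applies to $v_j$. Part (ii) and Fatou's lemma give $\|(z-M)_+\|_{2;B_1}\le C\delta$ for $u$. Letting $\delta\to0$ proves \eqref{zM}.

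Because of (H2), inner variations show that $u$ satisfies the energy-momentum equations
\[\Div\big(F^TF-(\tfrac12n+g)I\big)=0;\]
see \cite{Ba02,BOP2}. So the symmetric matrix field
\[\mathbf B=(M+\tfrac12n+g)I-F^TF=(M-z)I+\cof(F^TF)\]
is divergence free. It is positive semidefinite in $B_1$ by \eqref{zM}, and $\tr\mathbf B=2(M+g)\ge n$. Testing with radial vector fields gives, for a.e.\ $\rho$,
\[\int_{B(x,\rho)}\tr\mathbf B=\rho\int_{S(x,\rho)}\mathbf B\nu\cdot\nu\le\rho\int_{S(x,\rho)}\tr\mathbf B.\]
Thus $\rho^{-1}\int_{B(x,\rho)}\tr\mathbf B$ is nondecreasing, which proves \eqref{morrey}. Morrey's Dirichlet growth theorem \cite[Theorem 3.5.2]{Mo} gives the H\"older estimate.
\end{proof}

The exponent is optimal. The example is a body pressed into a narrow neck.

\begin{proposition}\label{p:sharp}
Let $h(s)+\ln s$ be bounded near $0$ and let $h$ grow linearly at infinity, as in \cite{Be}. Let $\om=(-1,1)^2$ and $\alpha\in(1/2,1)$. There are boundary data $u_0^\eps$, $0\le\eps\le1$, of uniformly bounded energy, which are homeomorphisms for $\eps>0$, with the following properties. No minimizer for $u_0^0$ belongs to $C^{0,\alpha}_\loc(\om)$. The minimizers for $u_0^\eps$ are not bounded in $C^{0,\alpha}_\loc(\om)$ as $\eps\to0$.
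\end{proposition}
\begin{proof}
Choose $1/2<\beta<\alpha$ and $1/\alpha<\kappa<1/\beta$. Set
\[u_0^\eps(x)=\big(t,\,(\eps+\exp(-|t|^{-\kappa}))\,x_2\big),\qquad t=|x_1|^\beta\,{\rm sgn}\,x_1.\]
The energy density is at most $C(|x_1|^{2\beta-2}+|x_1|^{-\beta\kappa})$, which is integrable.

Let $u$ be a minimizer. Its first component vanishes at some point $x^*=(x_1^*,0)$. Maps with positive Jacobian, bounded energy and these boundary values are equicontinuous on $\overline\om$, so $x^*$ stays away from $\partial\om$. For bounded $\psi$, the integral $\int\psi(u_1)\det\nabla u$ depends only on the boundary values. Hence
\[\int_{\{|u_1|<s\}}\det\nabla u\le4s(\eps+\exp(-s^{-\kappa})).\]
Suppose $|u(x)-u(x^*)|\le K|x-x^*|^\alpha$ on a fixed disc about $x^*$, and take $s=K\rho^\alpha$. If $\rho$ is small and $\eps\le\exp(-s^{-\kappa})$, Jensen's inequality gives
\[\fint_{B(x^*,\rho)}h(\det\nabla u)\ge c\rho^{-\alpha\kappa},\]
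with $c=c(K)>0$. But $h(d)\le g_+(d)+C(1+d)$, so by \eqref{morrey} the left-hand side is at most $C/\rho$. As $\alpha\kappa>1$, this is impossible for small $\rho$.
\end{proof}

\section{Positivity of the Jacobian and differentiability}\label{s:diff}

In this section we assume (H3) as well. Let $\reg$ be the open set of points near which $u$ is $C^1$ with $\det\nabla u>0$.

\subsection{Partial regularity}

\begin{lemma}\label{l:K}
If $\nabla u\in\sck$ a.e.\ on an open set, then on that set $u\in W^{2,2}_\loc$, $\nabla u$ is locally H\"older continuous, and \eqref{EL} holds with $f=0$.
\end{lemma}
\begin{proof}
Let $\xi\in C_c^1(\GL,\R^{2\times2})$ be the identity on $\sck$, and apply Lemma \ref{l:approx} on a small disc $U=D$. By Proposition \ref{p:z}(i), $\xi(\nabla v_j)$ is bounded in $W^{1,2}_\loc$. So $\nabla u=\xi(\nabla u)\in W^{1,2}_\loc$. Outer variations are admissible and give \eqref{EL}. By \eqref{q1}, $|D^2u|^2\le C(\Div\omega-\nabla g\cdot J)$. In view of \eqref{gradz} and \eqref{gJ}, Lemma \ref{l:hole} applies.
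\end{proof}

\begin{lemma}\label{l:nondeg}
Let $v_j\to v$ be as in Lemma \ref{l:approx}, and let $x_0\in D$ and $A\in\GL$. Suppose that
\[\fint_{\Gamma\cap B(x_0,r)}|\nabla v-A|\to0\quad\text{as }r\to0\]
for some open cone $\Gamma$ with vertex $x_0$. Then for each $\kappa>0$ there is $r_1>0$ such that $|\nabla v_j-A|\le\kappa$ on $B(x_0,r_1)$ for all large $j$.
\end{lemma}
\begin{proof}
With $d_0=\det A$, let
\[k_j(F)=h_j(\det F)-h_j(d_0)-h_j'(d_0)(\det F-d_0)\ge0.\]
The integrand of $E_j$ equals $W_j:=\frac12|F|^2+k_j$ up to a null Lagrangian. On a small ball about $A$, independent of $j$, we have $-\frac14I\le D^2k_j\le CI$ and $k_j+|F-A||Dk_j|\le C|F-A|^2$.

Take a logarithmic cut-off function $0\le\phi\le1$, supported in this ball and equal to $1$ on a smaller ball $\{|F-A|\le\rho_0\}$, for which $|F-A||D\phi|+|F-A|^2|D^2\phi|$ is sufficiently small. Then $\tilde W_j=\frac12|F|^2+\phi k_j$ satisfies
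\[\tfrac12I\le D^2\tilde W_j\le CI,\qquad\tilde W_j\le W_j,\qquad\tilde W_j=W_j\text{ for }|F-A|\le\rho_0.\]

Let $\kappa'\ll\min\{\kappa,\rho_0\}$. Choose $r_2\le\kappa'$ small, and then $r_1$ with $\ln(r_2/r_1)$ large. Average over $(r_1,r_2)$ with respect to $dr/r$, using the hypothesis, strong convergence and Proposition \ref{p:z}(i). For each large $j$ we find $r\in(r_1,r_2)$ such that $|\nabla v_j-A|\le\kappa'$ at some point of $S=S(x_0,r)$, and
\[r\int_{S\cap\{|\nabla v_j-A|\le\rho_0\}}|D^2v_j|^2\le\kappa'^2.\]
Since $\nabla v_j$ is continuous, $|\nabla v_j-A|\le C\kappa'$ on all of $S$. After rescaling to the unit disc, $v_j|_S$ is therefore within $C\kappa'$, in $W^{2,2}(S)$, of an affine map with gradient $A$.

Let $w$ minimize $\int_{B(x_0,r)}\tilde W_j(\nabla w)+|w-v_j|$ with $w=v_j$ on $S$. By Lemma \ref{app1}, $|\nabla w-A|\le C\kappa'\le\min\{\kappa,\rho_0\}$. Integrating over $B(x_0,r)$, the minimality of $v_j$ gives
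\[\int\tilde W_j(\nabla v_j)\le\int W_j(\nabla v_j)\le\int W_j(\nabla w)+|w-v_j|=\int\tilde W_j(\nabla w)+|w-v_j|.\]
So $v_j$ also minimizes the strictly convex functional that defines $w$. Hence $v_j=w$.
\end{proof}

Taking $U=D$ in Lemma \ref{l:nondeg} and applying Lemma \ref{l:K}, we see that every Lebesgue point of $\nabla u$ at which the Jacobian is positive lies in $\reg$. Thus $\reg$ has full measure.

\subsection{An estimate in the deformed configuration}

Proposition \ref{p:sharp} shows that the Jacobian cannot be bounded below in terms of the energy and the distance to $\partial\om$ alone. We therefore use cut-off functions in the target.

\begin{proposition}\label{p:g}
Let $w\in W^{2,2}_\loc(O)$ be an orientation-preserving $C^1$ diffeomorphism of $O$ onto $B(y_0,\rho)$ that solves \eqref{EL} for $h$ or for $h_j$. Suppose that $|f|\le1$, $f=0$ on $\{g>T_0\}$, $z\le M$ and $\int_O(1+n+|g|)\le E_0$. Then $g\le C(M,E_0,\rho,T_0)$ on $w^{-1}(B(y_0,\rho/2))$.
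\end{proposition}
\begin{proof}
We may assume $M\ge1$ and $T_0\ge0$. From $z\le M$ we get $n\le2(g+M)$ and $g\ge-M$. Also $d\le M$: either $g>0$ and $d<1$, or $d\le n/2\le M$.

Write $O_r=w^{-1}(B(y_0,r))$ and $G(r)=1+\sup_{O_r}g_+$. Let $\rho/2\le r<R\le3\rho/4$ and $r'=(r+R)/2$. Test \eqref{q1} with $\eta(w)^2$, where $\eta$ is a cut-off function between $B(y_0,r')$ and $B(y_0,R)$. By \eqref{q2}, $|F(\omega-gJ)|^2\le C(n^2+g^2)q$. Hence
\[\int_{O_{r'}}q\le C+\frac{C}{(R-r)^2}\int_{O_R}(n^2+g^2)\le\frac{CG(R)}{(R-r)^2}.\]
The gradient of $\tilde g=g\circ w^{-1}$ is $F^{-T}\nabla g=\Delta w-f$. So, by the last inequality in \eqref{q2},
\[\int_{B(y_0,r')}|\tilde g|+|\nabla\tilde g|\,dy=\int_{O_{r'}}(|g|+|\Delta w-f|)\,d\,dx\le\frac{CG(R)^{1/2}}{R-r}.\]
Consequently there is a circle about $y_0$, with radius in $(r,r')$, on which
\[\tilde g\le T:=T_0+CG(R)^{1/2}(R-r)^{-2}.\]
Lemma \ref{l:min}, with $d_*=\inf\{s>0:g(s)\le T\}$, gives $\tilde g\le T$ inside the circle. Thus $G(r)\le\frac12G(R)+C(R-r)^{-4}$, and the iteration lemma completes the proof.
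\end{proof}

\subsection{The regular set}

\begin{theorem}\label{t:main}
Assume (H1)--(H3), and let $u$ be a strong local minimizer.
\begin{itemize}
\item[(i)] The open set $\reg$ has full measure. On it, $\nabla u$ is locally H\"older continuous and $u$ solves the Euler--Lagrange equations. If $h$ is smooth, so is $u|_{\reg}$.
\item[(ii)] Suppose $u=u_0$ on $\partial\om$, where $u_0$ is a homeomorphism of $\overline\om$ onto its image, and let $\om^*=u_0(\om)$. Then $\reg=u^{-1}(\om^*)$, and $u:\reg\to\om^*$ is a diffeomorphism.
\item[(iii)] For any boundary values, $x\in\reg$ if and only if $u$ is one-to-one near $x$. In particular, if $u$ is one-to-one then $\reg=\om$.
\end{itemize}
\end{theorem}

\begin{proof}
Part (i) has been proved, apart from its last assertion, which follows from Schauder theory. Part (iii) follows from the inverse function theorem and from (ii), applied on a disc about $x$ with $u_0=u$.

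We prove (ii). Let $B=B(y_0,\rho)\Subset\om^*$ with $2\rho<\gamma$, and let $D=u^{-1}(B)$. By Lemma \ref{app2}, $D$ is small and connected, and $u(\partial D)=\partial B$. Let $U$ be a nonempty finite union of discs whose closures lie in $D\cap\reg$. Let $v_j\to v$ be given by Lemma \ref{l:approx} with $\delta=1$, all extended by $u$ outside $D$.

Since $v=u$ on $U$, Lemma \ref{l:nondeg} applies at each point of $\overline U$. So for large $j$, $\nabla v_j(\overline U)$ lies in a fixed compact subset of $\GL$. In particular, $v_j$ is harmonic near every point of $D$ at which $\det\nabla v_j\le0$, since both $f$ and $h_j''(\det\nabla v_j)$ vanish near such a point.

\textbf{Step 1: behaviour at $\partial D$.} Let $x_1\in\partial D$, let $r$ be small, and let $e$ be a unit vector. Suppose $c$ exceeds $e\cdot v_j$ on $S(x_1,r)$ and exceeds $e\cdot u$ on $B(x_1,r)$. Let $\psi$ equal $(e\cdot v_j-c)_+$ in $B(x_1,r)$ and zero elsewhere. Then $\psi\in W^{1,2}_0(D)$.

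Replacing $v_j$ by $v_j-\psi e$ lowers the Dirichlet term by $\frac12\int|\nabla\psi|^2$ and does not increase $|v_j-u|$. Nor does it increase the term involving $h_j$, because $h_j(d)\ge h_j(0)+h_j'(0)d$ and $\int_{\{\psi>0\}}\det\nabla v_j=0$. Hence $\psi=0$. The same truncation on all of $D$ shows that $v_j(D)\subset\overline B$.

The set $u^{-1}(\partial B)$ is a nondegenerate continuum that contains $\partial D$ and is disjoint from $D$. So every small circle about $x_1$ meets the complement of $D$, and on almost every such circle $v_j$ is continuous and agrees with $u$ at some point. The Courant--Lebesgue lemma provides such circles on which the oscillation of $v_j$ is small. It follows that
\[|v_j(x)-u(x_1)|\le\varpi(|x-x_1|)\qquad(x\in D,\ x_1\in\partial D),\]
for a modulus of continuity $\varpi$ independent of $j$ and $U$. Therefore $v_j$ is continuous on $\om$. Moreover the preimages of $B(y_0,\rho/2)$ under $v_j$ and $v$ lie in a set $D'\Subset D$ that is independent of $j$ and $U$.

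\textbf{Step 2: $v_j$ is a diffeomorphism of $D$ onto $B$.} Each function $e\cdot v_j$ is harmonic near its critical points in $D$. If it were constant on an open subset of $D$, it would by unique continuation be constant on $\overline D$, contrary to $v_j(\partial D)=\partial B$. Hence it has no local extrema in $D$.

Suppose $\det\nabla v_j(x_0)=0$. Then for some $e$ the function $l=e\cdot(v_j-v_j(x_0))$ has a critical point at $x_0$. A neighbourhood of $x_0$ splits into at least four sectors in which $l$ has alternating signs.

Each component of $\{l>0\}\cap D$ has in its closure a point of $\partial D$ where $l>0$, since $l$ has no local maxima. All such points belong to
\[u^{-1}\big(\{y\in\partial B:e\cdot(y-v_j(x_0))>0\}\big).\]
This set is connected by Lemma \ref{app2}, and $l>0$ on it. So all the positive sectors lie in one component of the open set $\{l>0\}\subset\om$. The same is true of the negative sectors and $\{l<0\}$. Joining two positive sectors by an arc in $\{l>0\}$ and closing it through $x_0$ gives a Jordan curve that separates two negative sectors. This is a contradiction.

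Thus $\det\nabla v_j\ne0$ in $D$, and it is positive because it is so on $U$. Then $v_j:D\to B$ is a proper local diffeomorphism. As $D$ is connected and $B$ is simply connected, it is a diffeomorphism.

\textbf{Step 3: regularity of $v$.} The functions $z$ and $g$ associated with $v_j$ are bounded on $\overline U$ uniformly in $j$, and $f=0$ outside $U$. Proposition \ref{p:z}(iii) bounds $z$ from above on $D'$. Proposition \ref{p:g} then bounds $g$ from above on $v_j^{-1}(B(y_0,\rho/4))$. These bounds depend on $U$ but not on $j$.

Passing to the limit almost everywhere, $\nabla v$ lies in a compact subset of $\GL$ on $O=v^{-1}(B(y_0,\rho/4))$. Since $v$ minimizes $E(\cdot\,;D)$, Lemma \ref{l:K} shows that $v\in C^1\cap W^{2,2}_\loc(O)$, and that $v$ solves \eqref{EL} there with $f=0$. Its fibres are discrete, and they are connected by Lemma \ref{app2}. So $v$ is a diffeomorphism of $O$ onto $B(y_0,\rho/4)$.

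\textbf{Step 4: conclusion.} Apply Theorem \ref{t:holder} to $v$. This gives $z\le M$ on $D'$, where $M$ depends only on $h$, $E(u;D)$ and ${\rm dist}(D',\partial D)$. Proposition \ref{p:g}, now applied to $v$ itself with $T_0=0$, gives $g\le C$ on $v^{-1}(B(y_0,\rho/8))$. Neither $M$ nor $C$ depends on $U$.

Since $v=u$ on $U$, there is a set $\sck$, independent of $U$, such that $\nabla u\in\sck$ on $U\cap u^{-1}(B(y_0,\rho/8))$. The sets $U$ exhaust $D\cap\reg$, which has full measure in $D$. By Lemma \ref{l:K}, $u^{-1}(B(y_0,\rho/8))\subset\reg$.

As $y_0$ was arbitrary, $u^{-1}(\om^*)\subset\reg$. Conversely, $u$ is an open map on $\reg$ and $u(\om)\subset\overline{\om^*}$. So $u(\reg)$ lies in the interior of $\overline{\om^*}$, which is $\om^*$ by invariance of domain. Finally, the fibres of $u$ over $\om^*$ are nonempty, discrete and connected, so each is a single point.
\end{proof}

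\appendix
\section*{Appendix}
\renewcommand{\thesection}{A}
\setcounter{definition}{0}

The first result is the boundary version of Morrey's theorem on convex integrals in the plane.

\begin{lemma}\label{app1}
Let $\tilde W\in C^{1,1}(\R^{2\times2})$ satisfy $\nu I\le D^2\tilde W\le\nu^{-1}I$. Let $w\in W^{1,2}(B_1,\R^2)$ solve $\Div D\tilde W(\nabla w)=f$, with $w=Ax+\psi$ on $S=\partial B_1$. Then
\[\|\nabla w-A\|_{\infty;B_1}\le C(\nu)\big(\|\psi\|_{2,2;S}+\|f\|_{\infty;B_1}\big).\]
\end{lemma}
\begin{proof}
We may assume $A=0$ and $D\tilde W(0)=0$. By Meyers' theorem \cite{Me}, there is $k=k(\nu)\in(2,4)$ such that solutions of $\Div(\mathbf a\nabla\varphi)=\Div\mathbf g$, with measurable symmetric coefficients $\nu I\le\mathbf a\le\nu^{-1}I$, satisfy
\[\|\nabla\varphi\|_k\le C(\|\mathbf g\|_k+\|\varphi\|_{1,2;S}),\]
together with the corresponding interior estimate. Here we have used $W^{1,2}(S)\subset W^{1-1/k,k}(S)$.

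Apply this first to $w$. Then apply it to the difference quotients of $w$ under translations, in the interior, and under rotations of the disc. In the latter case $|\mathbf g|\le C(|\nabla w|+|f|)$. This bounds $w$ in $W^{2,k}(B_{1/2})$ and the angular derivative $\partial_\theta w$ in $W^{1,k}(B_1)$.

Away from the origin, the equation now bounds $D\tilde W(\nabla w)x/|x|$ in $W^{1,k}$. By uniform convexity, $\partial_rw$ is a Lipschitz function of this quantity, of $\partial_\theta w$ and of $x$. So $w$ is bounded in $W^{2,k}(B_1)\subset C^1(\overline{B_1})$.
\end{proof}

The second result is a well-known consequence of degree theory; see \cite{Sv88}.

\begin{lemma}\label{app2}
Let $u\in W^{1,2}(\om,\R^2)$ have positive Jacobian a.e.\ and the boundary values of a homeomorphism $u_0$ of $\overline\om$. Let $\om^*=u_0(\om)$. Then $u\in C(\overline\om)$ and $\om^*\subset u(\om)\subset\overline{\om^*}$. The preimage of each connected open set $O\Subset\om^*$, and of each continuum in $\om^*$, is connected.
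\end{lemma}
\begin{proof}
Continuity up to the boundary follows from the truncation used in Lemma \ref{l:approx} and the Courant--Lebesgue lemma.

Let $O$ be a bounded connected open set whose closure misses $u_0(\partial\om)$, and let $O'$ be a component of $u^{-1}(O)$. The degree of $u$ on $O'$ is constant on $O$, and it equals $|O|^{-1}\int_{O'}\det\nabla u>0$. These degrees add up to the degree of $u_0$, which has absolute value $1$ on $\om^*$ and is $0$ outside $\overline{\om^*}$. So there is exactly one component in the first case and none in the second.

The preimage of a continuum is the intersection of the closures of the preimages of its $\eps$-neighbourhoods. It is therefore a decreasing intersection of continua.
\end{proof}

\end{document}
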